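# The Best Limit of Split Artin–Schreier Towers over Fields of Non-Square Order

Claude

*Autonomous unpublished manuscript*

## Introduction

This note determines, up to an additive error of 2, the best limit of an Artin–Schreier tower that is étale over the affine line and splits all its rational points, when the ground field is neither prime nor of square order. Curves are smooth, projective and absolutely irreducible. Let $N_q(g)$ be the largest number of rational points on a curve of genus $g$ over $\mathbf F_q$. Drinfeld and Vladuts [D-V] proved
$$A(q):=\limsup_{g\to\infty}\frac{N_q(g)}{g}\le \sqrt q-1. \tag{1}$$
For square $q$ equality holds by Ihara [I], and Garcia and Stichtenoth [G-S] reached it with explicit Artin–Schreier towers.

From now on let
$$q=p^{2m+1}=p\ell^2,\qquad \ell=p^m,\qquad m\ge1 .$$
Zink [Z] showed that $A(p^3)\ge 2(p^2-1)/(p+2)$. Van der Geer and van der Vlugt [G-V] attained this value over $\mathbf F_8$ with an explicit Artin–Schreier tower, and pointed out that the quality of (1) for non-square $q$ is unknown. Their construction was extended to cubic fields in [B-G-S]. Then [B-B-G-S] proved, for all our $q$,
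$$A(q)\ge 2\Big(\frac1{\ell-1}+\frac1{p\ell-1}\Big)^{-1}. \tag{2}$$
As far as I know, (1) and (2) are still the best published bounds; see the survey [B].

Call $C\to\mathbf P^1$ a *split cover* if

- it is a composite of Artin–Schreier covers of degree $p$ over $\mathbf F_q$,
- it is unramified outside $\infty$, and
- every point of $\mathbf A^1(\mathbf F_q)$ splits completely.

It need not be Galois or recursively defined. Let $\Lambda(q)$ be the supremum of $\lim \#C_i(\mathbf F_q)/g(C_i)$ over all infinite towers of split covers. Over square fields such towers attain (1), see (2.4). For our $q$ put
$$(\tau,s)=\begin{cases}(3\ell,\ q)&\text{if } p=2,\\ (4\ell,\ q^2)&\text{if } p=3,\\ (p\ell,\ 1)&\text{if } p\ge5.\end{cases}$$
We prove that every split cover satisfies
$$\#C(\mathbf F_q)\le qs+1+\frac{2q}{\tau}\,g(C), \tag{3}$$
and that the coefficient of the genus is essentially best possible:
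$$\frac{2q}{\tau}-2\le\Lambda(q)\le\frac{2q}{\tau}. \tag{4}$$
So as $m\to\infty$ the ratio $\Lambda(q)/(\sqrt q-1)$ tends to $2\sqrt2/3$ for $p=2$, to $\sqrt3/2$ for $p=3$, and to $2/\sqrt p$ for $p\ge 5$.

In characteristics 2 and 3 this says that split towers cannot improve the leading term of (2). The reason is that every split cover whose upper ramification breaks are below $\tau+1$ is a quotient of the Suzuki curve or the Ree curve, respectively. This is a non-abelian strengthening of Lauter's description [L] of these curves as ray class fields. The lower bound in (4) comes from explicit towers, which improve (2) for every odd $p$. For instance $A(125)\ge124/15$, where (2) gives $48/7$.

These results do not determine $A(q)$. The upper bound concerns split covers and, by (4.2), free orbits of rational points under $p$-groups. It does not apply to the tower of [G-V] itself, which has several branch points.

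Throughout, $k=\mathbf F_q$, $n=2m+1$, $F=k(x)$, $z=x^q-x$ and $K=k(z)$.

## §1 The matrix equation

A finite Galois $p$-extension of $K$ or $F$ that is unramified outside $\infty$ and has a completely split rational place is totally ramified at $\infty$. Otherwise the inertia group would lie in a normal subgroup of index $p$. That would give an unramified, hence constant, extension of degree $p$, in which no rational place splits.

We obtain covers by pulling back the Lang isogeny along a product of one-parameter subgroups, as Nori did in [N] for other purposes. Let $I$ be a finite nilpotent associative $\mathbf F_p$-algebra. Take $e_0,\dots,e_{h-1}\in I$, where $e_j^2=0$, or else $p$ is odd and $e_j^3=0$. Then $u_j(X)=\exp(Xe_j)$ is defined and $u_j(X+X')=u_j(X)u_j(X')$. Choose powers $Q_0,\dots,Q_{h-1}$ of $p$, and let $\phi$ raise the coordinates in an $\mathbf F_p$-basis of $I$ to the $q$-th power. Consider
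$$\phi(Y)=Y\,U(z),\qquad U(z)=u_0(z^{Q_0})\cdots u_{h-1}(z^{Q_{h-1}}),\qquad Y\in 1+I\otimes\overline K. \tag{5}$$
In a basis adapted to the powers of $I$, equation (5) reads
$$y_i^q-y_i=R_i(z,y_1,\dots,y_{i-1}),$$
with polynomials $R_i$ divisible by $z$.

Fix a solution $Y$ and put $M=K(y_1,y_2,\dots)$ and $N=[M:K]$. Any two solutions differ by a left factor in $1+I\otimes k$, so $M/K$ is a Galois $p$-extension. The equations define a finite étale $k[z]$-algebra that is split above $z=0$. Hence:

- $\mathcal O=k[z,y_1,y_2,\dots]$ is the integral closure of $k[z]$ in $M$;
- $M$ has $N$ rational places above $z=0$;
- $\infty$ is the only ramified place, and it is totally ramified.

At a place above $z=1$ the reduction $\overline Y$ satisfies $\phi^t(\overline Y)=\overline Y\,U(1)^t$. Taking $t$ to be the degree of that place gives
$$N\ge \text{the order of } U(1). \tag{6}$$

Extend the data to all $j\in\mathbf Z$ by $e_{j+h}=e_j$ and $Q_{j+h}=qQ_j$. For $i<j$ put
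$$U_{ij}=u_i(z^{Q_i})\cdots u_{j-1}(z^{Q_{j-1}}),$$
a polynomial in a fractional power of $z$. We bound the ramification through the radius of convergence of Taylor series, an idea familiar from $p$-adic differential equations.

**(1.1) Proposition.** *Let $r>0$ and suppose that $U_{ij}e_jU_{ij}^{-1}$ has degree at most $rQ_j$ in $z$ for all $i<j$. Then $2g(M)-2\le rN-1$.*

*Proof.* Let $v$ be the normalized valuation of $M$ at infinity and put $\deg=-v/N$, so that $\deg z=1$. Extend $\deg$ to the perfect closure of $M$. For an element of the algebra, take the maximum over its coordinates.

Define $Y_j$ for $j\in\mathbf Z$ by $Y_0=Y$ and $Y_{j+1}=Y_ju_j(z^{Q_j})$. By (5) we have $Y_{j+h}=\phi(Y_j)$, so $\deg Y_i^{\pm1}\to0$ as $i\to-\infty$. Since $Y_j=Y_iU_{ij}$, the hypothesis gives
$$\deg\,(Y_je_jY_j^{-1})\le rQ_j. \tag{7}$$

As $M/K$ is separable, there is a unique $k$-embedding $T:M\to M[[\epsilon]]$ with $T(z)=z+\epsilon$ and $T(y)\equiv y \bmod \epsilon$. The coefficient of $\epsilon$ in $T(y)$ is $dy/dz$. Because the $Q_j$ are powers of $p$,
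$$Y\,U(z+\epsilon)=W\,Y\,U(z),\qquad W=\prod_{j=0}^{h-1}\exp\big(\epsilon^{Q_j}Y_je_jY_j^{-1}\big).$$
By (7) the coefficient of $\epsilon^c$ in $W^{\pm1}$ has degree at most $cr$.

Write $T(Y)=JY$. Applying $T$ to (5) gives $\phi(J)=JW$, that is, $J=\phi(J)W^{-1}$. Here $J\equiv1 \bmod\epsilon$ and $\phi(\epsilon)=\epsilon^q$. Induction on $c$ shows that the coefficient of $\epsilon^c$ in $J$ also has degree at most $cr$.

Fix $r'>r$. It follows that $T$ maps $\mathcal O$ into the ring of series $\sum a_c\epsilon^c$ with $\deg a_c-cr'\to-\infty$. On this ring the logarithmic Gauss norm
$$\Big\|\sum a_c\epsilon^c\Big\|=\max_c\,(\deg a_c-cr')$$
is additive on products. Let $y\in\mathcal O$ have characteristic polynomial $X^N+c_1X^{N-1}+\dots+c_N$ over $k[z]$. There is only one place at infinity, so all conjugates of $y$ have the same degree. Therefore
$$\|T(c_i)\|\le\deg c_i\le i\deg y,$$
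and hence $\|T(y)\|\le\deg y$. Looking at the coefficient of $\epsilon$ and letting $r'\to r$, we find
$$v(dy/dz)\ge v(y)-rN .$$
By Riemann–Roch we may choose $y\in\mathcal O$ with $v(y)$ prime to $p$. Then $v(dy)=v(y)-1$, so $v(dz)\le rN-1$. The differential $dz$ has no other zeros or poles. $\square$

## §2 The two towers

In each construction below, $I=I_D$ depends on an integer $D\ge2$, and $I_D$ is a quotient of $I_{D+1}$. Compatible solutions of (5) give fields $M_2\subseteq M_3\subseteq\cdots$. One coordinate of $Y$ satisfies $y^q-y=z$, so these fields contain $F$ and are split covers of the $x$-line. If their degrees are unbounded, (1.1) shows that the tower has limit at least $2/r$.

The first tower is modelled on the Drinfeld modules behind [B-B-G-S].

**(2.1) Proposition.** *For every $p$ we have $\Lambda(q)\ge 2\big(\frac1{\ell-1}+\frac1{p\ell-1}\big)^{-1}$.*

*Proof.* Let $I_D$ be the algebra of strictly lower triangular matrices on a basis $v_0,\dots,v_D$, and put $v_{D+1}=0$. Take $h=n$, $Q_j=p^j$ and
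$$e_jv_a=\begin{cases}v_{a+1}&\text{if } a\equiv2j \pmod n,\\0&\text{otherwise.}\end{cases}$$
Then $e_ie_j=0$ unless $i\equiv j-m\pmod n$, or equivalently $j\equiv i-(m+1) \pmod n$. In particular $e_j^2=0$.

The expansion of $U_{ij}e_jU_{ij}^{-1}$ consists of terms
$$\pm\, z^{\sum p^{j_t}+\sum p^{j'_t}}\;e_{j_a}\cdots e_{j_1}\,e_j\,e_{j'_1}\cdots e_{j'_b},$$
with $j>j_1>j_2>\cdots$ and $j>j_1'>j_2'>\cdots$. In a non-zero term we have $j_t\le j-tm$ and $j'_t\le j-t(m+1)$. So (1.1) applies with $r=1/(\ell-1)+1/(p\ell-1)$.

It remains to show that the degrees are unbounded. The coefficient of $v_c$ in $U(1)^tv_0$ counts the sequences $tn>j_1>\dots>j_c\ge0$ with $j_1\equiv0$ and $j_{i+1}\equiv j_i-m \pmod n$. A longest one has $j_1=(t-1)n$, all steps equal to $m$, and $j_c<m$. Any other sequence of that length would end at least $n$ lower, so there is no other. Hence $U(1)^t\ne1$ when $D\ge tn$, and we conclude by (6). $\square$

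For $q=8$ this gives the value $3/2$ of [G-V]. The second tower uses the two positive generators of the twisted affine Lie algebra $A_2^{(2)}$.

**(2.2) Proposition.** *For $p=3$ we have $\Lambda(q)\ge (q-1)/(2\ell+1)$. For $p\ge5$ we have $\Lambda(q)\ge2(q-1)/(p\ell+5)$.*

*Proof.* Let $I_D$ consist of the $3\times3$ matrices over $\mathbf F_p[t]/(t^D)$ that are strictly upper triangular modulo $t$. Take $h=2$ and
$$e_0=tE_{31},\quad Q_0=1,\qquad e_1=E_{12}+E_{23},\quad Q_1=\ell .$$
Conjugation by $u_0(X)$ has degree at most 2 in $X$, and conjugation by $u_1(X)$ has degree at most 4. Therefore
$$\deg\,(U_{i0}e_0U_{i0}^{-1})\le\sum_{c\ge1}\frac{4\ell+2}{q^c}=\frac{4\ell+2}{q-1}.$$
Since $e_0e_1e_0=0$, the matrix $u_0(z)e_1u_0(z)^{-1}$ is only linear in $z$. Hence
$$\deg\,(U_{i1}e_1U_{i1}^{-1})\le1+\frac{4\ell+2}{q-1}=\ell\cdot\frac{p\ell+4+1/\ell}{q-1}.$$
By periodicity, (1.1) applies with $r=(4\ell+2)/(q-1)$ for $p=3$, and with $r=(p\ell+5)/(q-1)$ for $p\ge5$.

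In $\mathrm{GL}_3(\mathbf F_p[t])$ the matrix $U(1)$ has trace $3+t/2$, so it has infinite order. Its order modulo $t^D$ is therefore unbounded, and we conclude by (6). $\square$

**(2.3) Remark.** Since
$$(q-1)\Big(\frac1{\ell-1}+\frac1{p\ell-1}\Big)>p\ell+\ell+p,$$
the bounds in (2.2) are strictly larger than (2).

**(2.4) Remark.** Section 1 is valid over any finite field. If $q$ is a square, use $2\times2$ matrices with $e_0=tE_{21}$, $e_1=E_{12}$, $Q_0=1$ and $Q_1=\sqrt q$. The same argument gives $r=(2\sqrt q+2)/(q-1)$, and so a tower of split covers attaining (1).

## §3 The covers with small ramification

Call a finite Galois $p$-extension $M/F$ *admissible* if it is unramified outside $\infty$ and all places $x=a$ with $a\in k$ split completely. Write $H^v$ for the ramification groups of $H=\mathrm{Gal}(M/F)$ at infinity, in the upper numbering [S, Ch. IV]. They are normal in $H$, because $\infty$ is totally ramified.

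Call an admissible extension *small* if $H^{\tau+1}=1$. The upper numbering is compatible with quotients. So composita and Galois subextensions of small extensions are small, and so are their conjugates under the translations $x\mapsto x+a$.

Define a field $S$ by $S=F(y_1)$ for $p=2$, by $S=F(y_1,y_2)$ for $p=3$, and by $S=F$ for $p\ge5$, where
$$y_i^q-y_i=x^{i\ell}(x^q-x).$$
For $p=2$ this is the function field of the Suzuki curve, and for $p=3$ that of the Ree curve. In these two cases Artin–Schreier reduction shows that the subextensions of degree $p$ are given by $w^p-w=f$ with
$$f=\sum_{i=1}^{p-1}\big(c_ix^{p\ell+i}-c_i^{\ell}x^{i\ell+1}\big),\qquad c_i\in k \text{ not all } 0. \tag{8}$$
Their breaks are of the form $p\ell+i\le\tau$. Thus in all cases $S$ is small and $[S:F]=s$.

The next lemma is the cyclotomic coset computation that underlies [L], carried out up to $\tau$.

**(3.1) Lemma.** *Every small extension of degree $p$ is contained in $S$.*

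*Proof.* Write the extension as $w^p-w=f$ with $f\in k[x]$, all of whose non-constant terms have exponents prime to $p$. The splitting condition says that $\mathrm{Tr}_{k/\mathbf F_p}f(a)=0$ for all $a\in k$. In particular we may drop the constant term. The break is $d=\deg f$, so $d\le\tau\le q-2$.

The polynomial $f+f^p+\dots+f^{p^{n-1}}$ vanishes modulo $x^q-x$, so its term in $x^d$ must cancel. Hence $d\equiv p^td'\pmod{q-1}$ for some exponent $d'\le d$ of $f$ and some $0<t<n$. Multiplication by $p^t$ rotates the $n$ digits in base $p$. Therefore
$$d'=b+p^{n-t}a,\qquad d=a+p^tb,$$
with positive integers $a,b$ prime to $p$. Since $d,d'\le\tau<p^{m+2}$, we get $\{t,n-t\}=\{m,m+1\}$. Thus
$$\{d,d'\}=\{\,i+p\ell j,\ j+\ell i\,\}$$
with $i,j$ positive and prime to $p$, and with $p\ell j<\tau$ and $\ell i<\tau$.

For $p\ge5$ this is impossible. For $p\le3$ it forces $j=1$ and $i\le p-1$, so $d=p\ell+i$. Subtracting a polynomial (8) lowers the degree and preserves the conditions on $f$. By induction $f$ has the form (8). $\square$

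Now let $p\le3$. The extension $S/K$ is Galois. Its group $\Gamma$ consists of the maps $\sigma(a,b,c)$ given by
$$x\mapsto x+a,\qquad y_1\mapsto y_1+a^\ell x+b,\qquad y_2\mapsto y_2+2a^\ell y_1+a^{2\ell}x+c,$$
with $a,b,c\in k$. For $p=2$ one omits $y_2$ and $c$.

**(3.2) Lemma.** *Let $p\le 3$, let $G$ be a central extension of $\Gamma$ by a group $Z$ of order $p$, and let $H\subset G$ be the inverse image of $\mathrm{Gal}(S/F)$. Then $H$ is abelian.*

*Proof.* The commutator of $\sigma(a,*,*)$ and $\sigma(a',*,*)$ is $\sigma(0,\pm(a^\ell a'-aa'^\ell),*)$. For $p=3$, the commutator of $\sigma(a,*,*)$ and $\sigma(0,b,*)$ is $\sigma(0,0,\pm2a^\ell b)$.

Following Higman [H], we extend these $\mathbf F_p$-bilinear maps to $k$. As $m$ is prime to $n$, there is an isomorphism $k\otimes_{\mathbf F_p}k\cong k^{\mathbf Z/n}$ that sends $a\otimes1$ to $(a_i)$ with $a_i=a^{\ell^i}$. In these coordinates the two maps become
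$$[a,a']_i=\pm(a_{i+1}a'_i-a_ia'_{i+1}),\qquad [a,b]_i=\pm2a_{i+1}b_i. \tag{9}$$
Since $n\ge3$, the image of the first map spans the whole space, and for $p=3$ so does the image of the second. So the lower central series of $\Gamma$ is given by
$$\gamma_2\Gamma=\{a=0\}=\mathrm{Gal}(S/F),\qquad \gamma_3\Gamma=\{a=b=0\},\qquad \gamma_4\Gamma=1.$$
It follows that $H=Z\cdot\gamma_2G$ and $[H,H]=[\gamma_2G,\gamma_2G]\subseteq\gamma_4G\subseteq Z$.

For $p=2$ we have $\gamma_3G\subseteq Z$, hence $\gamma_4G=1$, and we are done.

For $p=3$ we may assume that $\gamma_4G=Z$. Then $L=\bigoplus_{i=1}^4\gamma_iG/\gamma_{i+1}G$ is a graded Lie algebra over $\mathbf F_3$ that agrees with that of $\Gamma$ in degrees at most 3. We must show that $[L_2,L_2]=0$. Let $\alpha_i$ and $\beta_i$ be the standard bases of $L_1\otimes k$ and $L_2\otimes k$. By (9),
$$[\alpha_i,\alpha_{i+1}]=\pm\beta_i,\qquad[\alpha_i,\beta_j]=0\ \text{ unless } i=j+1 .$$
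The Jacobi identity gives
$$\pm[\beta_i,\beta_j]=[\alpha_i,[\alpha_{i+1},\beta_j]]-[\alpha_{i+1},[\alpha_i,\beta_j]],$$
which vanishes unless $i\in\{j,j+1\}$. By antisymmetry it also vanishes unless $j\in\{i,i+1\}$. As $n\ge3$, only the case $i=j$ remains, and there the bracket is zero. $\square$

**(3.3) Theorem.** *Every small extension of $F$ is contained in $S$.*

*Proof.* Let $M$ be small. Replace it by the compositum of $S$ and all conjugates of $M$ over $K$. Then $M\supseteq S$ is still small, and $G=\mathrm{Gal}(M/K)$ is a $p$-group. Put $H=\mathrm{Gal}(M/F)$. By (3.1), the fixed field of the Frattini subgroup $\Phi(H)$ is $S$. For $p\ge5$ this says that $\Phi(H)=H$, so $H=1$.

Let $p\le3$ and suppose that $\Phi(H)\ne1$. Being normal in the $p$-group $G$, it has a subgroup of index $p$ that is normal in $G$. Passing to the quotient, we may assume that $\Phi(H)$ has order $p$ and so is central in $G$.

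By (3.2) the group $H$ is abelian. Since $\Phi(H)\neq1$, it has a cyclic quotient of order $p^2$. The subfield of degree $p$ of the corresponding extension lies in $S$, so its break is at least $p\ell+1$.

In a local field of characteristic $p$ we have $(1+\mathfrak m^i)^p\subseteq1+\mathfrak m^{pi}$. By local class field theory [S, Ch. XV], the second upper break of the cyclic extension is therefore at least $p(p\ell+1)$. This exceeds $\tau+1$, contradicting smallness. $\square$

## §4 The number of points and the best limit

**(4.1) Theorem.** *Every split cover $C\to\mathbf P^1$ satisfies*
$$\#C(\mathbf F_q)\le qs+1+\frac{2q}{\tau}\,g(C).$$

*Proof.* Let $d$ be the degree of the cover. Its Galois closure is admissible, with group $H$ say. In particular $\infty$ is totally ramified, and $\#C(\mathbf F_q)=qd+1$.

Let $o(v)$ be the number of orbits of $H^v$ on the $d$ embeddings of $k(C)$ into the Galois closure. The different exponent $\delta$ at infinity is the Artin conductor of this permutation representation [S, Ch. VI], so
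$$\delta=\int_{-1}^{\infty}\big(d-o(v)\big)\,dv .$$
For $v\le1$ we have $H^v=H$ and $o(v)=1$. The fixed field of the normal subgroup $H^{\tau+1}$ is small. So by (3.3), for $v\le\tau+1$,
$$o(v)\le[H:H^{\tau+1}]\le s.$$
The Hurwitz formula now gives
$$2g(C)-2\ge-2d+2(d-1)+\tau(d-s),$$
that is, $d\le s+2g(C)/\tau$. $\square$

For orbits of $p$-groups, no hypothesis on the ramification is needed.

**(4.2) Theorem.** *Let $C$ be a curve of genus $g\ge2$ over $\mathbf F_q$, and let $G$ be a $p$-group of $\mathbf F_q$-automorphisms of $C$. If some rational point has trivial stabilizer in $G$, then*
$$|G|\le qs+\max(4,\,2q/\tau)\,g .$$

*Proof.* Put $\rho=(2g-2)/|G|>0$ and apply the Hurwitz formula to $C\to C/G$. For odd $p$, each geometric branch point contributes at least $4/3$ to $\rho$. For $p=2$ it contributes either $1$ or at least $3/2$. Hence $\rho\ge1/2$, and so $|G|\le4(g-1)$, unless $C/G$ is rational with a single geometric branch point.

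In the remaining case that branch point is rational. Identify $k(C/G)$ with $K$ so that the branch point is $\infty$ and the free orbit lies over $z=0$. Then $M=k(C)\cdot F$ is admissible over $F$. Let $H=\mathrm{Gal}(M/F)$.

The extension $F/K$ has degree $q$ and the single break 1. So for $u>1$ we have $\mathrm{Gal}(M/K)^u=H^{1+q(u-1)}$. By (3.3) it follows that $[G:G^u]\le qs$ for $u\le1+\tau/q$. The computation in (4.1) then gives $2g\ge(\tau/q)(|G|-qs)$. $\square$

Combining the upper bound with the towers of §2 gives the main result.

**(4.3) Theorem.** *Let $q=p^{2m+1}$ with $m\ge1$, and put*
$$\lambda=\frac{2q}{\tau}=\begin{cases}\tfrac43\cdot2^m&\text{if } p=2,\\[2pt] \tfrac32\cdot3^m&\text{if } p=3,\\[2pt] 2p^m&\text{if } p\ge5.\end{cases}$$
*Every infinite tower of split covers over $\mathbf F_q$ has limit at most $\lambda$, and there is an explicit one with limit at least $\lambda-2$.*

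*Proof.* The upper bound follows from (4.1). For the lower bound use (2.1) if $p=2$ and (2.2) if $p$ is odd, together with the inequalities
$$\frac{2(\ell-1)(2\ell-1)}{3\ell-2}\ge\frac{4\ell}3-2,\qquad \frac{3\ell^2-1}{2\ell+1}\ge\frac{3\ell}2-2,\qquad \frac{2(p\ell^2-1)}{p\ell+5}\ge2\ell-2\quad(p\ge5).$$
Each is checked by clearing denominators. $\square$

The number $\lambda$ is smaller than $\sqrt q-1$ for $p=2$ and $m\ge4$, for $p=3$ and $m\ge2$, and for all $p\ge5$. Over these fields, therefore, no tower of split covers attains the Drinfeld–Vladuts bound.
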